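\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\XX}{{\mathfrak X}}
\newcommand{\PP}{{\mathfrak P}}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
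\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Physical measures and mixing for dissipative systems\\
driven by deterministic chaotic forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider smooth dissipative systems in a Hilbert space, driven by a bounded
force that is generated by a finite-dimensional deterministic system, namely by
$m$ copies of the circle map $x\mapsto Nx$. Such a force has finite entropy and
no conditional densities, so it lies outside the existing theory of mixing for
randomly forced equations. Under a linearised controllability assumption we
prove that, if $N$ and then $m$ are large, the system has finitely many physical
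measures, and these describe the time averages for every initial state of the
system and almost every initial state of the driver. The thresholds for $N$ and
$m$ do not depend on the amplitude of the force. If the unforced system is
globally stable, then the physical measure is unique and the system is
exponentially mixing in the dual-Lipschitz metric. No assumption is made on the
signs of the Lyapunov exponents, and no inertial manifold is required. The proof
lifts the dynamics to a Markov chain on a space of graphs and couples two copies
of this chain by rearranging the digits of the driver. The results apply to the
two-dimensional Navier--Stokes system with any viscosity.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $H$ and $E$ be Hilbert spaces of finite or infinite dimension. We study the
long-time behaviour of a dissipative system
\begin{equation}\label{sys}
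u_k=S(u_{k-1},\eta_k),\qquad k\ge1,
\end{equation}
where $S:H\times E\to H$ is a smooth map and $\{\eta_k\}$ is a bounded stationary
process in $E$. The main example is the time-one map of a parabolic equation,
with $\eta_k$ the restriction of the force to the interval $[k-1,k)$.

For independent $\eta_k$, and for white-forced equations, mixing is well
understood; see \cite{KS12,HM06,KNS20} and the recent works \cite{LLS26,LLL26}.
Forces with memory were treated by Kuksin and Shirikyan \cite{KS25,KS26} and by
Gao and Kuksin \cite{GK26}. They prove exponential mixing when the conditional
law of $\eta_{k+1}$, given the past, has Lipschitz densities along suitable
finite-dimensional subspaces and is a Lipschitz function of the past in total
variation. The survey \cite{Kuk26} names the last condition as the most
restrictive one. All these proofs share one mechanism. Two nearby solutions are
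brought closer by a small shift of the force, and the shift hardly changes the
law of the force because that law has densities.

The mechanism is not available for a most natural kind of bounded mixing force,
the output of another chaotic system. Such a force receives no new randomness
after time zero, and its trajectories form a finite-dimensional family. Together
with its driver, \eqref{sys} is then a deterministic system, and the analogy with
SRB measures pointed out in \cite{KS25,GK26} becomes an actual question about the
physical measures of that system. The goal of this paper is to answer it for a
class of expanding drivers, in finite and in infinite dimension.

Let $\T=\R/\Z$ and let $\phi:\T\to E$ be a smooth closed curve. For integers
$N\ge2$, $m\ge1$ and weights $\lambda_1,\dots,\lambda_m>0$ with
$\sum\lambda_i\le1$ we set
\begin{equation}\label{force}
\om_k=N\om_{k-1}\in\T^m,\qquad \eta_k=\eta(\om_{k-1}),\qquad
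\eta(\om)=\sum_{i=1}^m\lambda_i\,\phi(\om^i).
\end{equation}
If $\om_0$ is uniformly distributed, then $\{\eta_k\}$ is a bounded stationary
process with exponentially decaying correlations and with entropy at most
$m\log N$. The law of $(\eta_1,\dots,\eta_k)$ is carried by a smooth image of
$\T^m$, however large $k$ is. Hence the density assumption of \cite{KS25,GK26}
fails for every non-zero subspace of $E$.

We impose two conditions on the system. They are stated informally here and
precisely in Section~\ref{s1}.
\smallskip

\noindent{\bf (S1)} The system has a compact absorbing set, and the operators
$D_uS$ are compact.
\smallskip

\noindent{\bf (S2)} The closed span of the vectors $D_\eta S(u,\eta)\phi'(x)$,
$x\in\T$, is the whole of $H$, or at least it contains a determining subspace
with a small enough constant.
\medskip

\noindent{\bf Theorem A.} {\it Assume {\rm(S1)} and {\rm(S2)}. There is $N_0$,
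and for each $N\ge N_0$ there is $m_0$, such that the following holds for
$m\ge m_0$ and for any weights $\lambda_i$. The deterministic system \eqref{sys},
\eqref{force} has finitely many invariant measures $\mu_1,\dots,\mu_p$ such that,
for every $u_0\in H$ and almost every $\om_0\in\T^m$, the empirical measures of
the trajectory $(\om_k,u_k)$ converge to one of them.}
\medskip

Since $N_0$ and $m_0$ do not depend on the weights, the force may be arbitrarily
small. So for every system of this class, whatever its dynamics, there is a
single chaotic driver which, coupled to it with any strength, however small,
makes the number of physical measures finite.
\medskip

\noindent{\bf Theorem B.} {\it Assume in addition that $\phi(0)=0$ and that the
unforced system is globally exponentially stable. Then there is only one such
measure $\mu$, and for uniformly distributed $\om_0$ and every $u_0\in H$,
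\[
\|\cD(\om_k,u_k)-\mu\|_L^*\le C(|u_0|)\,e^{-\alpha k},\qquad k\ge0,
\]
where $\alpha>0$ and $\|\cdot\|_L^*$ is the dual-Lipschitz distance.}
\medskip

The mean value of the force in Theorem~B may be as large as we please, so the
theorem is not about a perturbation of a stable regime.
\medskip

\noindent{\bf Corollary C.} {\it Theorems A and B apply to the two-dimensional
Navier--Stokes system in a bounded domain, with any viscosity. In Theorem~A an
arbitrary time-periodic force may be added to the chaotic one.}
\medskip

Let us compare these results with what is known in smooth ergodic theory. For
large $N$ the map $(\om,u)\mapsto(N\om,S(u,\eta(\om)))$ is partially hyperbolic,
with centre $H$. Finiteness of physical measures, which Palis \cite{Pal00}
conjectured for typical systems, is known for partially hyperbolic maps whose
centre is mostly contracting or mostly expanding \cite{BV00,ABV00,Dol00}. Without
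a sign condition, Tsujii \cite{Tsu05} proved it for generic endomorphisms of
surfaces, where the centre is one-dimensional. Quantitative results for a
one-dimensional centre are given in \cite{DL16,CL22}, and for isometric centres in
\cite{Dol02}. For general fibre maps over a strongly expanding base, Giulietti,
Marmi and Tanzi \cite{GMT22} obtained decay of correlations up to an error, which
becomes small as the expansion grows but does not tend to zero with time. For
parabolic PDEs, SRB measures were constructed near Hopf bifurcations
\cite{LWY13}. Theorem~A is a deterministic and infinite-dimensional counterpart of
Ara\'ujo's finiteness theorem for absolutely continuous random perturbations
\cite{Ara00}. It does not settle Palis's conjecture, since our perturbation
enlarges the phase space. We know of no earlier theorem that gives finiteness of
physical measures, or mixing, for a deterministically forced Navier--Stokes system
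at an arbitrary Reynolds number.

The proof starts from a Markovian lifting, as in \cite{KS25,GK26}, but from a
different one. Given the first $k$ base-$N$ digits of $\om_0$, the state $u_k$ is
a smooth function of $\om_k$. These functions, called leaves, form a Markov chain
with finitely many transitions; they are the standard pairs of Dolgopyat
\cite{Dol04}. The core of the paper is Theorem~\ref{t_sq}. It says that two leaves
at a distance $\delta$ can be coupled, by rearranging the digits, so that after
$O(|\log\delta|)$ steps their distance is a higher power of $\delta$.

Theorem~\ref{t_sq} follows from an $L^2$ estimate for an oscillatory sum over the
digits, which rests on the transversality of different leaves, as in
\cite{Tsu01,Tsu05,AGT06}. The new difficulty is to prove transversality in
infinite dimension. One would like to recover the digits from the slope of a
leaf, one at a time and backwards in time. This requires the trajectory $u_t$ to
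be known with increasing precision, and a parabolic equation cannot be solved
backwards. We show that the information about the trajectory that has to be
supplied is bounded \emph{on average} by a constant per step, which does not
depend on $m$ (Lemma~\ref{l_det}), whereas each digit carries an amount
proportional to $m$. The determinant argument used for this is inspired by the
proof of Craig and Simon \cite{CS83} that the integrated density of states is
log-H\"older continuous.

Our theorems do not contain those of \cite{KS25,GK26}, since we ask more of the
map $S$, and the driver has a special form. Drivers with small $N$ or $m$, and
forces that take finitely many values, remain open.

Sections~\ref{s1} and~\ref{s2} describe the setting and the lifting.
Section~\ref{s3} states the main results and derives them from
Theorem~\ref{t_sq}, which is proved in Section~\ref{s4}. Applications are given in
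Section~\ref{s5}.

\subsection*{Notation and conventions}
Hilbert spaces are real and separable. We write $|\cdot|$ for norms of vectors,
$\|\cdot\|$ for norms of operators, and $\mathsf P_G$ for the orthogonal
projection to a subspace $G$. The law of a random variable $\xi$ is $\cD(\xi)$.
For a function $f$ on a metric space, $\osc f=\sup f-\inf f$ and
$\|f\|_L=\sup|f|+\Lip f$. The distance $\|\mu-\mu'\|_L^*$ is the supremum of
$|\mu(f)-\mu'(f)|$ over $\|f\|_L\le1$.

Constants $K,K_1,K_2,\dots$ depend only on the data of Section~\ref{s1} and on
$N$; \emph{they never depend on $m$ or on the weights}. Constants $C$ may depend
on $m$ and on the weights as well. We have not tried to optimise the numerical
exponents.

\section{The setting}\label{s1}

Let $S:H\times E\to H$ be a $C^\infty$ map, each derivative of which (including
$S$ itself) is bounded on bounded sets. Let $\phi:\T\to E$ be a $C^\infty$ curve,
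and let $\cK\subset E$ be a compact convex set containing $0$ and $\phi(\T)$. Then
$\eta(\om)\in\cK$ for all $m$ and all weights. We write
$S_k(u;\eta_1,\dots,\eta_k)$ for the solution of \eqref{sys} at time $k$.

\begin{description}
\item[(AC) Absorption and compactness.] {\sl There is a compact set $X\subset H$
such that $S(X\times\cK)\subset X$, and for each bounded set $B\subset H$ we have
$S_k(B;\cK^k)\subset X$ for some $k$. The operators $D_uS(u,\eta)$ are compact.}
\end{description}

We fix a ball $\cO\subset H$ containing the $1$-neighbourhood of $X$, and a number
$\Lambda\ge2$ such that $\|D_uS\|\le\Lambda$ on $\cO\times\cK$.

\begin{description}
\item[(ALC) Approximate linearised controllability.] {\sl If
$(u,\eta)\in X\times\cK$ and $\xi\in H$ is orthogonal to $D_\eta S(u,\eta)\phi'(x)$
for all $x\in\T$, then $|D_uS(u,\eta)^*\xi|\le\Lambda^{-501}|\xi|$.}
\end{description}

This holds if the span of the vectors $D_\eta S(u,\eta)\phi'(x)$ is dense in $H$.
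It also holds if the closure of the span contains a subspace $G_0$ with
$\|(I-\mathsf P_{G_0})D_uS\|\le\Lambda^{-501}$, that is, a determining subspace in
the sense of \cite{GK26} with a small constant. The last hypothesis is used only
for mixing.

\begin{description}
\item[(GD) Global dissipation.] {\sl We have $\phi(0)=0$, and there are $k\ge1$
and $q<1$ such that $|S_k(u;0,\dots,0)|\le q|u|$ for all $u\in H$.}
\end{description}

\begin{lemma}\label{l_basic}
Assume {\rm(AC)} and {\rm(ALC)}.

{\rm1)} There is $c_0>0$ such that, for $(u,\eta)\in X\times\cK$ and $\xi\in H$,
\[
|D_uS(u,\eta)^*\xi|\ge\Lambda^{-500}|\xi|\quad\Longrightarrow\quad
\max_{x\in\T}|\la\xi,D_\eta S(u,\eta)\phi'(x)\ra|\ge c_0|\xi|.
\]

{\rm2)} For each $\varkappa>0$ there is a finite-dimensional subspace $G\subset H$
such that, for $u,u'\in X$ and $\eta\in\cK$,
\[
\|(I-\mathsf P_G)D_uS(u,\eta)\|\le\varkappa,\qquad
|(I-\mathsf P_G)(S(u,\eta)-S(u',\eta))|\le\varkappa|u-u'|.
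\]
\end{lemma}

\begin{proof}
1) Otherwise there are points $(u_k,\eta_k)\to(u,\eta)$ and unit vectors
$\xi_k\rightharpoonup\xi$ which satisfy the first inequality, while the maximum
tends to zero. Then $\xi$ is orthogonal to all $D_\eta S(u,\eta)\phi'(x)$. Since
$D_uS$ is continuous and compact, $|D_uS(u,\eta)^*\xi|\ge\Lambda^{-500}$. As
$|\xi|\le1$, this contradicts (ALC).

2) Let $G_k$ be the span of the first $k$ vectors of an orthonormal basis. The
continuous functions $\|(I-\mathsf P_{G_k})D_uS\|$ decrease to zero. By Dini's
theorem they do so uniformly on the product of the closed convex hull of $X$ and
$\cK$. The second inequality follows by integrating along a segment.
\end{proof}

Let $C_\phi$ be a common bound for $|D_\eta S(u,\eta)\phi'(x)|$ and
$|D_\eta S(u,\eta)\phi''(x)|$ on $X\times\cK\times\T$. From now on we assume that
\begin{equation}\label{N0}
N\ge N_0:=\max\{\Lambda^{1000},\ 100\,\Lambda C_\phi/c_0\}.
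\end{equation}

\begin{definition}
A probability measure $\mu$ on $\T^m\times H$ is called {\it physical\/} if, for
some $u_0\in H$, the set of $\om_0\in\T^m$ such that
\begin{equation}\label{basin}
\frac1t\sum_{k=0}^{t-1}g(\om_k,u_k)\to\mu(g)\qquad
\text{for all }g\in C_b(\T^m\times H)
\end{equation}
has positive Lebesgue measure.
\end{definition}

A physical measure is invariant under \eqref{sys}, \eqref{force} and is supported
by $\T^m\times X$.

\section{Lifting to a Markov chain of leaves}\label{s2}

Denote $\cA=\{0,\dots,N-1\}^m$, $Q=[0,1)^m$ and $Q^+=[-1,2]^m$. We identify $\T^m$
with $Q$ and regard $\eta$ as a periodic function on $\R^m$. For a digit
$a\in\cA$, the inverse branch $\tau_a\om=(a+\om)/N$ maps $Q^+$ into itself. For a
map $\gamma:Q^+\to H$ we set
\[
\gamma^a(\om)=S\bigl(\gamma(\tau_a\om),\eta(\tau_a\om)\bigr),
\]
and for a word $a=a_1\dots a_t$ we define $\gamma^a$ by applying
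$a_1,\dots,a_t$ in this order.

Let $\om_0$ be uniformly distributed in $Q$, let $a_1,a_2,\dots$ be its base-$N$
digits, and let $u_0=\gamma(\om_0)$. The digits are independent and uniform in
$\cA$, the point $\om_t$ is uniform and independent of $a_1,\dots,a_t$, and
\begin{equation}\label{lift}
u_t=\gamma_t(\om_t),\qquad\text{where}\quad\gamma_t=\gamma^{a_1\dots a_t}.
\end{equation}
So $\{\gamma_t\}$ is a Markov chain. A non-random initial state corresponds to a
constant map $\gamma$.

We fix an integer $l\ge2$, which does not depend on $m$ or on the weights and is
specified in \eqref{l}. A {\it leaf\/} is a $C^l$ map $\gamma:Q^+\to H$ with values
in $X$ such that
\begin{equation}\label{leaf}
|\partial_i\gamma|\le\lambda_iL\quad(1\le i\le m),\qquad
\Lip D^k\gamma\le L_k\quad(1\le k\le l),\qquad L:=4C_\phi/N .
\end{equation}
The set of leaves is denoted by $\XX$ and is given the distance
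$\dist(\gamma,\gamma')=\sup|\gamma-\gamma'|$. It is compact by the
Arzel\`a--Ascoli theorem and interpolation between derivatives.

\begin{lemma}\label{l_leaf}
The numbers $L_1,\dots,L_l$ can be chosen so that the following holds.

{\rm1)} If $\gamma,\gamma'\in\XX$ and $a\in\cA$, then $\gamma^a\in\XX$ and
$\dist(\gamma^a,\gamma'^{\,a})\le\Lambda\dist(\gamma,\gamma')$.

{\rm2)} For each bounded set $B\subset H$ there is $t$ such that $\gamma^a\in\XX$
for all constant maps $\gamma\equiv u_0\in B$ and all words $a$ of length $t$.
\end{lemma}

\begin{proof}
For a map $\gamma$ with values in $X$ the chain rule gives
\[
\sup|\partial_i\gamma^a|\le N^{-1}\bigl(\Lambda\sup|\partial_i\gamma|
+\lambda_iC_\phi\bigr),\qquad
\Lip D^k\gamma^a\le N^{-k-1}\bigl(\Lambda\Lip D^k\gamma+p_k\bigr),
\]
where $p_k$ depends only on bounds for the derivatives of $\gamma$ of order at
most $k$. Since $\Lambda/N\le1/2$, these recursions are contractions. The fixed
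point of the first one is smaller than $\lambda_iL$, and we choose
$L_1,L_2,\dots$ successively, each larger than the corresponding fixed point. This
gives 1). By (AC), after a bounded number of steps the images of the constant maps
in 2) take values in $X$, and their derivatives of order at most $l+1$ are
bounded. The same recursions then bring them within the bounds \eqref{leaf}, one
order after another.
\end{proof}

The Markov operator of the chain on $\XX$ is
$\PP f(\gamma)=N^{-m}\sum_{a\in\cA}f(\gamma^a)$. It satisfies
$\osc\PP f\le\osc f$ and $\Lip\PP f\le\Lambda\Lip f$. For a bounded Lipschitz
function $g$ on $\T^m\times H$ we put
\begin{equation}\label{fg}
f_g(\gamma)=\int_Qg(\om,\gamma(\om))\,d\om .
\end{equation}
Then $\|f_g\|_L\le\|g\|_L$, and by \eqref{lift},
$f_g(\gamma_t)=\E\{g(\om_t,u_t)\mid a_1,\dots,a_t\}$. A probability measure $\pi$
on $\XX$ defines a probability measure $\mu_\pi$ on $\T^m\times X$ by the relation
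$\mu_\pi(g)=\pi(f_g)$.

\section{Main results}\label{s3}

\subsection{Statements}

\begin{theorem}\label{t_fin}
Assume {\rm(AC)} and {\rm(ALC)}, and let $N\ge N_0$. There is $m_0$, independent
of the weights, such that for $m\ge m_0$ the system \eqref{sys}, \eqref{force} has
finitely many physical measures. For every $u_0\in H$ and almost every
$\om_0\in\T^m$, relation \eqref{basin} holds with one of them.
\end{theorem}

\begin{theorem}\label{t_mix}
Assume in addition {\rm(GD)}. Then the physical measure $\mu$ is unique, and there
is $\alpha>0$ such that, for uniformly distributed $\om_0$ and any $u_0\in H$,
\[
\|\cD(\om_t,u_t)-\mu\|_L^*\le Ce^{-\alpha t},\qquad t\ge0,
\]
where $C$ can be chosen uniformly for $u_0$ in bounded sets.
\end{theorem}

Both theorems are consequences of the following squeezing property of the lifted
system.

\begin{theorem}\label{t_sq}
Assume {\rm(AC)} and {\rm(ALC)}, and let $N\ge N_0$. There is $m_0$, independent
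of the weights, such that for $m\ge m_0$ there are numbers $C_*,n_*$ with the
following property. If $n\ge n_*$ and two leaves satisfy
$\dist(\gamma,\gamma')\le N^{-100n}$, then there is a pair of random words $A,A'$,
each uniformly distributed in $\cA^{103n}$, such that
\[
\IP\bigl\{\dist(\gamma^A,\gamma'^{\,A'})>\Lambda^{-98n}N^{-100n}\bigr\}
\le C_*\Lambda^{-n}.
\]
\end{theorem}

\subsection{Derivation of Theorems \ref{t_fin} and \ref{t_mix} from
Theorem \ref{t_sq}}

Let $\beta=\log\Lambda/(2\log N)$. For a large integer $n_0$ define
\[
n_{i+1}=\lceil(1+\beta)n_i\rceil,\qquad t_0=0,\qquad t_{i+1}=t_i+103n_i .
\]
Then $\Lambda^{-98n_i}N^{-100n_i}\le N^{-100n_{i+1}}$, and
$\Lambda^{-n_i}\le e^{-ct_{i+1}}$ with some $c>0$ independent of $n_0$.

Let $\dist(\gamma,\gamma')\le N^{-100n_0}$ and $t_i\le t<t_{i+1}$. We apply
Theorem~\ref{t_sq} with $n=n_0,\dots,n_{i-1}$ in turn, and stop at the first
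failure. If no failure occurs, we use the bound on $\Lip\PP f$ for the remaining
$t-t_i$ steps, noting that $\Lambda^{103n_i}N^{-100n_i}\le\Lambda^{-n_i}$. This
gives
\begin{equation}\label{ren}
|\PP^tf(\gamma)-\PP^tf(\gamma')|\le C_*\sum_{j<i}\Lambda^{-n_j}
\osc\PP^{t-t_{j+1}}f+\Lambda^{-n_i}\Lip f .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t_fin}]
{\it Step 1: Empirical measures of the chain.} By \eqref{ren} with $n_0\to\infty$,
the family $\{\PP^tf\}$ is equicontinuous for Lipschitz $f$, and hence for every
$f\in C(\XX)$. We now use a classical argument for equicontinuous Markov operators
(cf.\ \cite{Bre60,Jam64}). By the mean ergodic theorem,
$t^{-1}\sum_{s<t}\PP^sf$ converges uniformly to a function $\bar f=\PP\bar f$, and
$f-\bar f$ is a uniform limit of functions $h-\PP h$. The law of large numbers for
bounded martingale differences shows that
$t^{-1}\sum_{s<t}(f-\bar f)(\gamma_s)\to0$ a.s. The bounded martingale
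$\bar f(\gamma_s)$ converges a.s. Using a countable dense set of functions $f$, we
see that a.s.\ the empirical measures of $\{\gamma_s\}$ converge to a random
measure $\pi$, with $\pi(f)=\lim\bar f(\gamma_s)$ for all $f$. This measure is
stationary, and
\begin{equation}\label{erg}
\bar f\equiv\pi(f)\quad\text{on }\supp\pi,\quad\text{for all }f\in C(\XX).
\end{equation}

{\it Step 2: Finiteness.} Let $\pi\ne\pi'$ be stationary measures satisfying
\eqref{erg}. Their supports are disjoint, and are invariant under all maps
$\gamma\mapsto\gamma^a$. Take a Lipschitz function $f:\XX\to[0,1]$ equal to $1$ on
$\supp\pi$ and to $0$ on $\supp\pi'$. Then $\PP^tf(\gamma)-\PP^tf(\gamma')=1$ for
all $t$, $\gamma\in\supp\pi$ and $\gamma'\in\supp\pi'$. Fix $n_0$ with
$C_*\sum_j\Lambda^{-n_j}\le1/2$. Letting $t\to\infty$ in \eqref{ren}, we find that
the two supports are at a distance at least $N^{-100n_0}$. Since $\XX$ is compact,
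only finitely many stationary measures satisfy \eqref{erg}.

{\it Step 3: Back to the original system.} Let $u_0\in H$. By Lemma~\ref{l_leaf},
$\gamma_t\in\XX$ for large $t$. For a bounded Lipschitz function $g$ put
$Z_t=g(\om_t,u_t)-f_g(\gamma_t)$, so that $\E\{Z_t\mid a_1,\dots,a_t\}=0$. If $s<t$
are large, the digits $a_1,\dots,a_t$ determine the leaf $\gamma_s$, and determine
$\om_s$ up to an error $CN^{s-t}$. Hence $|\E Z_sZ_t|\le CN^{s-t}$, and
$t^{-1}\sum_{s<t}Z_s\to0$ a.s. Using a countable dense set of functions on the
compact set $\T^m\times X$, we conclude that \eqref{basin} holds a.s.\ with
$\mu=\mu_\pi$, where $\pi$ is one of the finitely many measures of Step~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_mix}]
{\it Step 1: Irreducibility.} Let $0^t$ be the word of $t$ zero digits. We claim
that $\dist(\gamma^{0^t},\gamma'^{\,0^t})\to0$ uniformly in
$\gamma,\gamma'\in\XX$. By (GD), the origin is a fixed point of
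$S_k(\cdot\,;0,\dots,0)$, where the derivative has norm at most $q$. By continuity
there are $r,\varepsilon>0$ and $q'<1$ such that, for forces in $\cK$ of norm at
most $\varepsilon$, the map $S_k$ sends the ball $\{|u|\le r\}$ into itself and is
$q'$-Lipschitz there, and all trajectories from $X$ enter this ball after a fixed
number of iterations of $S_k$. Along the word $0^t$ the force at step $s$ has norm
at most $CN^{s-t}$, since $\phi(0)=0$. So all forces, except a fixed number of the
last ones, have norm at most $\varepsilon$. The claim follows.

{\it Step 2: Renewal.} Choose $n_0$ so that $C_*\sum_j\Lambda^{-n_j/2}\le1/2$, and
then $t_*\ge1$ so that the word $0^{t_*}$ brings any two leaves within the distance
$N^{-100n_0}$. This word has probability $p=N^{-mt_*}$. Let $\|f\|_L\le1$ and
$O_t=\osc\PP^tf$. Using the same first $t_*$ digits for two leaves, we derive from
\eqref{ren} that
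\[
O_{t+t_*}\le(1-p)O_t+p\Bigl(C_*\sum_{j:\,t_{j+1}\le t}\Lambda^{-n_j}
O_{t-t_{j+1}}+e^{-ct}\Bigr).
\]
Take $\alpha\in(0,c/2]$ such that $(1-p/4)e^{\alpha t_*}\le1$, and let
$C_0=4e^{\alpha t_*}$. The bound $O_t\le C_0e^{-\alpha t}$ is obvious for $t<t_*$.
If it holds up to time $t$, then, since
$\Lambda^{-n_j}e^{\alpha t_{j+1}}\le\Lambda^{-n_j/2}$,
\[
O_{t+t_*}\le C_0e^{-\alpha t}\bigl(1-p+p/2+p/4\bigr)\le C_0e^{-\alpha(t+t_*)} .
\]
So it holds for all $t$. Therefore the chain has a unique stationary measure $\pi$,
and $|\PP^tf-\pi(f)|\le C_0e^{-\alpha t}$. It remains to take $f=f_g$ and
$\mu=\mu_\pi$, and to use item 2) of Lemma~\ref{l_leaf}.
\end{proof}

\section{Proof of Theorem \ref{t_sq}}\label{s4}

The proof goes in three stages. In Section~\ref{s4.1} we construct the coupling,
assuming a bound for an oscillatory sum. In Section~\ref{s4.2} this bound is
reduced to a counting problem for words, which is solved in Sections~\ref{s4.3}
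and~\ref{s4.4}.

Throughout, $n$ is large, the constants $K$ and $C$ do not depend on $n$ or on the
leaves, and
\[
M=N^n,\qquad R=\Lambda^n,\qquad\delta=M^{-100},\qquad
\rho=N^{-100}\Lambda^{-200}.
\]
By \eqref{N0}, $R^{1000}\le M$. Let $G\simeq\R^d$ be the subspace given by item 2)
of Lemma~\ref{l_basic} for $\varkappa=\rho/2$. The number $d$ does not depend on
$m$.

We fix leaves with $\dist(\gamma,\gamma')\le\delta$ and put
$\Delta=\gamma'-\gamma$. Since the second derivatives of leaves are bounded,
Landau's inequality gives
\begin{equation}\label{landau}
|\Delta|\le\delta,\qquad\|D\Delta\|\le C\delta^{1/2}.
\end{equation}
We also fix a word $b\in\cA^n$; all estimates are uniform in $b$. For $a\in\cA^n$
let $a_1\dots a_{2n}$ be the concatenation $ab$. Given $\om\in Q^+$ and
$|s|\le2R$, we define a trajectory by
\begin{equation}\label{traj}
\begin{gathered}
\om_{2n}=\om,\qquad\om_{t-1}=\tau_{a_t}\om_t,\qquad\eta_t=\eta(\om_{t-1}),\\
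u_0=\gamma(\om_0)+s\Delta(\om_0),\qquad u_t=S(u_{t-1},\eta_t),\qquad1\le t\le2n .
\end{gathered}
\end{equation}
For $s=0$ and $s=1$ it lies in $X$, and ends at $\gamma^{ab}(\om)$ and
$\gamma'^{\,ab}(\om)$ respectively. The forces $\eta_t$ with $t>n$ depend only on
$b$ and $\om$. The symbol $\E_a$ denotes the average over $a\in\cA^n$.

\subsection{Construction of the coupling}\label{s4.1}

{\it Step 1: Cells.} Take a non-negative function
$\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{c\in\Z^d}\chi(\cdot-c)\equiv1$. Put
$r_t=\rho^{t-n}$, and for $c=(c_{n+1},\dots,c_{2n})\in(\Z^d)^n$ set
\[
\chi_c(u_{n+1},\dots,u_{2n})=\prod_{t=n+1}^{2n}
\chi\bigl(r_t^{-1}\mathsf P_Gu_t-c_t\bigr).
\]
These functions form a partition of unity. Consider two trajectories in $X$ with
the same forces for $t>n$, and let $w_t$ be their difference. If the factors of
$\chi_c$ up to time $t$ are positive on both of them, then
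$|w_{t'}|\le2\sqrt d\,r_{t'}+\frac\rho2|w_{t'-1}|$ for $n<t'\le t$. By induction,
\begin{equation}\label{FP}
|w_t|\le K_0r_t,\qquad K_0=\max\{4\sqrt d,\diam X\}.
\end{equation}
This is the Foia\c s--Prodi estimate \cite{FP67}. It implies that
$|w_{t+1}|\le\Lambda K_0\rho^{-1}r_{t+1}$, so given $c_{n+1},\dots,c_t$ there are at
most $K$ possible values of $c_{t+1}$. Hence, for fixed $b$ and $\om$, the set
$\cC$ of those $c$ for which $\chi_c$ is positive on some trajectory in $X$ has at
most $K^n$ elements.

By Fourier inversion, $\chi_c$ is a superposition of the functions
$\exp\bigl(i\sum_t\la\theta_t,u_t\ra\bigr)$, where
$\theta=(\theta_{n+1},\dots,\theta_{2n})\in G^n$, with respect to a complex measure.
The modulus $\mathsf m(d\theta)$ of this measure does not depend on $c$, and its
total mass is at most $K^n$. So there is $K_1$ such that
$|\cC|\,\mathsf m(G^n)\le K_1^n$. We now specify the integer $l$ of
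Section~\ref{s2} by requiring that
\begin{equation}\label{l}
K_1\le\Lambda^{l-2}.
\end{equation}
This is legitimate, since $K_1$ depends only on $\Lambda$, $\rho$, $d$, $\chi$ and
$\diam X$. Let
\[
\Theta=\{\theta\in G^n:\ |\theta_t|\le\delta^{-1}R^{201}\text{ for all }t\}.
\]
As $\hat\chi$ decays rapidly and $r_t\ge r_{2n}=\delta R^{-200}$, we have
\begin{equation}\label{tail}
|\cC|\,\mathsf m(G^n\setminus\Theta)\le CnK_1^nR^{-l}\le CR^{-1}.
\end{equation}

{\it Step 2: An oscillatory sum.} Take $\psi\in C_c^\infty(-1,1)$ with integral one
and with vanishing moments of orders $1,\dots,l-1$, and put
$\psi_R(s)=R^{-1}\psi(s/R)$. Define a signed measure $\sigma$ on $[-2R,2R]$ by
\[
\int f\,d\sigma=f(1)-f(0)-\int\bigl(\psi_R(s-1)-\psi_R(s)\bigr)f(s)\,ds .
\]
Its total variation is bounded, and it annihilates polynomials of degree less than
$l$. For the trajectory \eqref{traj} denote
\[
\varphi^a(\om,s)=\sum_{t=n+1}^{2n}\la\theta_t,u_t\ra,\qquad
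I_\theta(\om)=\E_a\int e^{i\varphi^a(\om,s)}\,\sigma(ds).
\]

\begin{proposition}\label{p_osc}
There is $K_2$ such that, for large $n$ and all $\theta\in\Theta$,
\[
\int_Q|I_\theta(\om)|\,d\om\le CR^{-l}+CK_2^{n/2}(1-1/N)^{mn/4}.
\]
\end{proposition}

This is proved in the next subsections. We define $m_0$ by the inequality
\begin{equation}\label{m0}
K_1K_2^{1/2}(1-1/N)^{m_0/4}\le\Lambda^{-1},
\end{equation}
and assume that $m\ge m_0$.

{\it Step 3: Matching the words.} Let $f_c(\om,s)=\E_a\chi_c(u_{n+1},\dots,u_{2n})$.
These numbers are non-negative, their sum over $c$ is one, and for $s\in\{0,1\}$
they vanish outside $\cC$. Since $\|\psi_R(\cdot-1)-\psi_R\|_{L^1}\le CR^{-1}$,
\[
\sum_c|f_c(\om,1)-f_c(\om,0)|\le CR^{-1}+\sum_{c\in\cC}\Bigl|\int f_c\,d\sigma\Bigr|
\le CR^{-1}+|\cC|\int|I_\theta(\om)|\,\mathsf m(d\theta).
\]
We integrate over $\om$. Relations \eqref{l}, \eqref{tail}, \eqref{m0} and
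Proposition~\ref{p_osc} give
\begin{equation}\label{TV}
\int_Q\sum_c|f_c(\om,1)-f_c(\om,0)|\,d\om\le CR^{-1}.
\end{equation}

For fixed $b$ and $\om$, choose $a$ uniformly, and then choose $c$ with the
probabilities $\chi_c$, evaluated on the trajectory with $s=0$. The law of $c$ is
$f_\cdot(\om,0)$. Define $(a',c')$ in the same way with $s=1$. We take a maximal
coupling of $c$ and $c'$, and then choose $a$ and $a'$ from their conditional laws.
All the sets involved are finite, so this can be done measurably in $\om$. Both $a$
and $a'$ are uniform. If $c=c'$, then by \eqref{FP}
\begin{equation}\label{close}
|\gamma^{ab}(\om)-\gamma'^{\,a'b}(\om)|\le K_0\delta R^{-200}.
\end{equation}

{\it Step 4: Completion of the proof.} Now let $b\in\cA^n$ and $\om\in Q$ be
independent and uniformly distributed, and choose $(a,a')$ as in Step~3. Let $e$ be
the word formed by the first $101n$ digits of $\om$, and put $A=abe$, $A'=a'be$.
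Each of the words $a$, $a'$ is independent of $(b,\om)$, so $A$ and $A'$ are
uniform in $\cA^{103n}$. By \eqref{TV}, inequality \eqref{close} holds with
probability at least $1-CR^{-1}$.

The inverse branch corresponding to $e$ maps $Q^+$ into the $CM^{-101}$-neighbourhood
of $\om$, and $M^{-101}\le\delta R^{-200}$. Leaves are uniformly Lipschitz, so on
this neighbourhood \eqref{close} remains true with a larger constant. Applying the
$101n$ digits of $e$, we get
\[
\dist(\gamma^A,\gamma'^{\,A'})\le C\delta R^{-200}\Lambda^{101n}=C\delta R^{-99}
\le\delta R^{-98}.
\]
This proves Theorem~\ref{t_sq}.\qed

\subsection{Proof of Proposition \ref{p_osc}}\label{s4.2}

Fix $\theta\in\Theta$. Let $\Phi^a(u_0,\om)$ be the sum $\sum_t\la\theta_t,u_t\ra$,
regarded as a function of $\om$ and of a free initial state $u_0$. If $u_0$ is
within $\delta^{1/2}$ of $X$, which is the case in \eqref{traj}, then the whole
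trajectory stays within $R^2\delta^{1/2}\le1$ of $X$. By the chain rule and
induction in $t$, the $k$-th derivative of $u_t$ with respect to $(u_0,\om)$ is then
bounded by $C\Lambda^{kt}$. Hence
\begin{equation}\label{der}
\|D^k\Phi^a\|\le Cn\,\delta^{-1}R^{201+2k}\le CM^{100+k},\qquad1\le k\le l .
\end{equation}

For the trajectory with $s=0$ we denote $J_t=D_uS(u_{t-1},\eta_t)$ and
$A_t=D_\eta S(u_{t-1},\eta_t)$. Setting $\theta_t=0$ for $t\le n$, we define
\begin{equation}\label{xi}
\xi_{2n}=\theta_{2n},\qquad\xi_t=\theta_t+J_{t+1}^*\xi_{t+1},\quad0\le t<2n .
\end{equation}
Thus $\xi_t$ is the gradient of the phase with respect to $u_t$. In particular,
$\xi_0=\nabla_u\Phi^a$. Clearly,
\begin{equation}\label{xiup}
|\xi_t|\le n\Lambda^{2n}\delta^{-1}R^{201}\le\delta^{-1}R^{204}.
\end{equation}
We call the word $a$ {\it active at $\om$\/} if $|\xi_0|\ge\delta^{-1}R^{-3}$, and
we write $v^a(\om)=\nabla_\om\varphi^a(\om,0)\in\R^m$. The next statement expresses
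the transversality of leaves.

\begin{proposition}\label{p_count}
There is $K_2$ such that, for large $n$, any $\om\in Q$ and any $v\in\R^m$, the set
\[
\cB=\{a\in\cA^n:\ a\text{ is active at }\om,\ \ |v^a(\om)-v|\le M^{75}\}
\]
satisfies $|\cB|\le K_2^n(1-1/N)^{mn/2}N^{mn}$.
\end{proposition}

We postpone its proof. Partition $Q$ into cubes of side $\delta^{1/2}=M^{-50}$. It
suffices to estimate the mean value of $|I_\theta|$ over each of them. Let $\om_*$
be the centre of a cube, and write $\om=\om_*+\delta^{1/2}y$ with $y\in[-1,1]^m$.
Below, activity of words and the vectors $v^a$ refer to the point $\om_*$.

{\it Step 1: Inactive words.} We have
$\partial_s\varphi^a=\la\nabla_u\Phi^a,\Delta(\om_0)\ra$. If $a$ is inactive, then
\eqref{landau} and \eqref{der} give, for all $y$ and $|s|\le2R$,
\[
|\partial_s\varphi^a|\le R^{-3}+C\delta M^{102}\delta^{1/2}\le R^{-2},\qquad
|\partial_s^k\varphi^a|\le CM^{100+k}\delta^k\le CR^{-2k}\quad(2\le k\le l).
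\]
So $|\partial_s^le^{i\varphi^a}|\le CR^{-2l}$. By Taylor's formula and the properties
of $\sigma$, the contribution of the inactive words to $I_\theta(\om)$ is at most
$CR^{-l}$.

{\it Step 2: Active words.} Write
\[
\varphi^a(\om_*+\delta^{1/2}y,s)=\delta^{1/2}\,v^a\cdot y+\Psi^{a,s}(y).
\]
For $1\le k\le l$, the $k$-th derivative of $(u_0,\om)$ in $y$ is bounded by
$CRM^{-50k}\le CM^{-49k}$. Therefore, by \eqref{der},
\[
\|D^k\Psi^{a,s}\|\le CM^{100-48k}\le CM^4,\qquad2\le k\le l .
\]
Further, $D\Psi^{a,0}(0)=0$. Passing from $0$ to $s$ changes $u_0$ by at most
$2R\delta$, and by \eqref{landau} it changes $D_yu_0$ by at most $CR\delta$. Hence
\[
\|D\Psi^{a,s}(0)\|\le CM^{102}R\delta M^{-49}+CM^{101}R\delta\le CM^2 .
\]
So all derivatives of $\Psi^{a,s}$ of orders $1,\dots,l$ are bounded by $CM^4$.

Take $\chi_0\in C_c^\infty((-1,1)^m)$, non-negative and equal to one on
$[-\frac12,\frac12]^m$. If $|v^a-v^{a'}|>M^{75}$, then
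$\delta^{1/2}|v^a-v^{a'}|>M^{25}$, and $l$ integrations by parts give
\[
\Bigl|\int\chi_0(y)\,e^{i(\varphi^a(\om,s)-\varphi^{a'}(\om,s'))}\,dy\Bigr|
\le CM^{-21l}.
\]
By Proposition~\ref{p_count} with $v=v^{a'}$, the remaining pairs of active words
form a fraction at most $K_2^n(1-1/N)^{mn/2}$ of all pairs. Thus the part
$I^{\rm act}$ of $I_\theta$ that comes from the active words satisfies
\[
\int\chi_0(y)\,|I^{\rm act}|^2\,dy\le CM^{-21l}+CK_2^n(1-1/N)^{mn/2}.
\]
Together with Step 1 and the Cauchy--Schwarz inequality, this proves
Proposition~\ref{p_osc}.\qed

\subsection{Refining the description of a trajectory}\label{s4.3}

In the rest of Section~\ref{s4}, the point $\om$ is fixed and $s=0$, so each word
$a\in\cA^n$ defines a trajectory in $X$. Objects corresponding to a second word $a'$
carry a prime, and $w_t=u_t'-u_t$. We put $B=N^2$ and
\[
\|w\|_j^2=\sum_{t=j}^{2n}B^{2(t-j)}|w_t|^2,\qquad0\le j\le2n .
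\]
In Section~\ref{s4.4} the digit $a_j$ will be constrained in terms of the
trajectory, provided that the latter is known with a fixed precision in the norm
$\|\cdot\|_j$. To pass from $j$ to $j-1$ we must gain a factor $B$ in precision at
all times $t\ge j$. Doing this separately for each $t$ would cost a factor
$K^{2n-j}$, which is far too much. The next two lemmas show that on average over $j$
the cost is bounded.

Let $\mathcal H_j=\ell^2(\{j,\dots,2n\};H)$, and let $J_{s,t}=J_t\cdots J_{s+1}$,
with $J_{t,t}=I$. For a word $a$ we define an operator $\cG_j$ in $\mathcal H_j$ by
\[
(\cG_jf)_t=\frac14\sum_{s=j}^tB^{t-j}B^{-2(s-j)}J_{s,t}f_s .
\]
It is the sum of a diagonal operator of norm $1/4$ and a compact operator. So only
finitely many of its singular values (approximation numbers)
$s_1(\cG_j)\ge s_2(\cG_j)\ge\dots$ exceed one. We denote their number by $d_j(a)$.
There is an operator of rank $d_j(a)$ at a distance at most one from $\cG_j$.

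\begin{lemma}\label{l_det}
For every word $a$ we have $\sum_{j=0}^{2n}d_j(a)\le2nd\log_2(4B\Lambda)$.
\end{lemma}

\begin{proof}
Let $V_j=\prod_k\max\{1,s_k(\cG_j)\}$. Then $V_j\ge1$ and $V_{2n}=1$. Write
$\mathcal H_{j-1}=H\oplus\mathcal H_j$. The definition of $\cG_j$ shows that
$\cG_{j-1}=(I\oplus\cG_j)\,\cT_j$, where
\[
\cT_j(f_{j-1},f_j,f_{j+1},\dots)=\bigl(\tfrac14f_{j-1},\ BJ_jf_{j-1}+B^{-1}f_j,\
B^{-1}f_{j+1},\ \dots\bigr).
\]
We split $J_j=\mathsf P_GJ_j+(I-\mathsf P_G)J_j$. Since $B\rho/2\le1/4$, the operator
$\cT_j$ is the sum of an operator of norm at most $1/2$ and an operator of rank at
most $d$ and norm at most $B\Lambda$. Hence, for every $p\ge0$,
\[
\prod_{k\le p}s_k(\cT_j)\le(4B\Lambda)^d\,2^{-p},\qquad
\prod_{k\le p}s_k(I\oplus\cG_j)\le V_j .
\]
The product of the first $p$ singular values is the norm of the $p$-th exterior
power, so it is submultiplicative. Taking $p=d_{j-1}(a)$, we obtain
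\[
V_{j-1}\le(4B\Lambda)^d\,2^{-d_{j-1}(a)}\,V_j .
\]
It remains to multiply these inequalities for $j=1,\dots,2n$, and to note that
$d_{2n}(a)=0$.
\end{proof}

\begin{lemma}\label{l_ref}
There is $r_*>0$, independent of $m$, $n$ and the weights, with the following
property. Let $0<r\le r_*$, and let $\cB'$ be a set of words, any two of which have
the same digits $a_t$ for $t>j$ and satisfy $\|w\|_j\le r$ and $|w_j|\le r^2$. Then
$\cB'$ can be split into at most $\min_{a\in\cB'}(1+16B)^{d_j(a)}$ parts, in each of
which any two words satisfy $\|w\|_j\le r/(2B)$.
\end{lemma}

\begin{proof}
Fix a word $a\in\cB'$ at which the minimum is attained, and let $a'\in\cB'$ vary. For
$t>j$ the forces coincide, so $w_t=J_tw_{t-1}+e_t$ with $|e_t|\le K|w_{t-1}|^2$. Put
$f_j=w_j$ and $f_t=B^{2(t-j)}e_t$ for $t>j$. Then
\[
\|f\|_{\mathcal H_j}\le|w_j|+KB^2\|w\|_j^2\le K'r^2 .
\]
The vector $z=(B^{t-j}w_t)_{t\ge j}$ equals $4\cG_jf$, and its norm is
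$\|w\|_j\le r$. So all these vectors $z$ lie within the distance $4K'r^2$ of a fixed
subspace of dimension $d_j(a)$. We choose $r_*$ so that $4K'r_*\le1/(8B)$. The
$r$-ball of the subspace can be covered by $(1+16B)^{d_j(a)}$ balls of radius
$r/(8B)$. We sort the words according to the ball that contains the projection of
$z$. Each part then has diameter at most $r/(2B)$.
\end{proof}

\subsection{Proof of Proposition \ref{p_count}}\label{s4.4}

{\it Step 1: Good times.} We call $j\in\{1,\dots,n\}$ {\it good\/} for a word $a$ if
\begin{equation}\label{good}
|\xi_t|\le\Lambda^{500(t-j+1)}|\xi_{j-1}|\qquad\text{for all }t=j,\dots,2n .
\end{equation}
An active word has at least $n/2$ good times. This is a version of Pliss's lemma
\cite{Pli72}, and the proof is as follows. Put
$y_t=\log_\Lambda(\delta|\xi_t|)-500t$ and $Y_t=\max_{t\le t'\le2n}y_{t'}$. Activity
gives $Y_0\ge-3n$, and \eqref{xiup} gives $Y_n\le-296n$. For $j\le n$ we have
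$|\xi_{j-1}|\le\Lambda|\xi_j|$, so $0\le Y_{j-1}-Y_j\le501$. This difference is
positive only if $j$ is good. So there are at least $293n/501\ge n/2$ good times.

\smallskip
{\it Step 2: The slope constrains the digit.} We claim that if $r>0$ is small
enough, independently of $m$ and of the weights, then the following holds for large
$n$. Let $a\in\cB$, and let $j$ be good for $a$. Then there is a set of at most
$(N-1)^m$ digits which contains $a_j'$ for every $a'\in\cB$ such that
\begin{equation}\label{near}
a_t'=a_t\ \text{ for }t>j,\qquad\|w\|_j\le r,\qquad
|w_{j-1}|+|\eta_j'-\eta_j|\le r .
\end{equation}

Let $\gamma_{j-1}=\gamma^{a_1\dots a_{j-1}}$, so that
$u_{j-1}=\gamma_{j-1}(\om_{j-1})$. Since
$\partial\om^i_{t-1}/\partial\om^i=N^{-(2n-t+1)}$, the chain rule gives, for the
$i$-th component of $v^a$,
\begin{equation}\label{slope}
\frac{N^{2n-j+1}}{\lambda_i}\,v^a_i=\sum_{t=j}^{2n}N^{t-j}
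\la A_t^*\xi_t,\phi'(\om^i_{t-1})\ra
+\frac1{\lambda_i}\la\xi_j,J_j\,\partial_i\gamma_{j-1}(\om_{j-1})\ra .
\end{equation}
We compare this with the same identity for $a'$.

For $t\ge j$ we have $\om_t'=\om_t$ and $|w_t|\le rB^{-(t-j)}$. By \eqref{good},
$|\xi_t|\le K\Lambda^{500(t-j)}|\xi_j|$. Note that $\Lambda^{501}\le N/2$ and
$B=N^2$. Subtracting the recursions \eqref{xi} for the two words, we get
\[
|\xi_t'-\xi_t|\le K\sum_{k=t}^{2n-1}\Lambda^{k-t}|w_k|\,|\xi_{k+1}|
\le Kr\,(2N)^{-(t-j)}|\xi_j|,\qquad t\ge j .
\]
By \eqref{near}, also $\|A_t'-A_t\|\le KrB^{-(t-j)}$ for $t\ge j$. Therefore
\begin{equation}\label{err}
\sum_{t=j}^{2n}N^{t-j}\,|A_t'^{\,*}\xi_t'-A_t^*\xi_t|\le Kr|\xi_j| .
\end{equation}
In particular, we may assume that $|\xi_j'|\le2|\xi_j|$. By \eqref{leaf} and
\eqref{N0}, the moduli of the last terms in \eqref{slope} for the two words add up to
at most $3\Lambda L|\xi_j|\le c_0|\xi_j|/8$. The left-hand sides differ by at most
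$2M^{77}/\lambda_i$. This is $o(|\xi_j|)$ as $n\to\infty$, because activity implies
that $|\xi_j|\ge\Lambda^{-n}|\xi_0|\ge M^{100}R^{-4}$.

For $t>j$ the arguments of $\phi'$ in \eqref{slope} are the same for both words. So,
in view of \eqref{err}, the function
\[
h(x)=|\xi_j|^{-1}\la\xi_j,A_j\phi'(x)\ra,\qquad x\in\T,
\]
which depends on $a$ but not on $a'$, satisfies
\begin{equation}\label{h}
|h(\om'^{\,i}_{j-1})-h(\om^i_{j-1})|\le Kr+c_0/8+o(1)\le c_0/4,\qquad i=1,\dots,m,
\end{equation}
if $r$ is small and $n$ is large.

Relation \eqref{good} with $t=j$ says that $|J_j^*\xi_j|\ge\Lambda^{-500}|\xi_j|$. So
$\max|h|\ge c_0$ by Lemma~\ref{l_basic}. The function $h$ has zero mean, hence it
vanishes somewhere. Thus at some point it differs from $h(\om^i_{j-1})$ by at least
$c_0/2$. Further, $|h'|\le C_\phi$, and the $N$ possible values of
$\om'^{\,i}_{j-1}=(a_j'^{\,i}+\om_j^i)/N$ form a $1/N$-net of $\T$. Since
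$C_\phi/N<c_0/4$, for each $i$ at least one value of $a_j'^{\,i}$ violates \eqref{h}.
This proves the claim.

\smallskip
{\it Step 3: Counting.} We fix $r\le\min\{r_*,1/2\}$ as in Step~2. We also fix a
partition of $X\times\cK$ into $K_3$ sets of diameter at most $r^2$ in the metric
$|u-u'|+|\eta-\eta'|$, and a partition of $X$ into at most $K_3$ sets of diameter at
most $r^2$.

We construct successively finer partitions $\cP_{2n},\cP_{2n-1},\dots,\cP_0$ of $\cB$
such that any two words in one element of $\cP_j$ satisfy
\begin{equation}\label{cell}
a_t'=a_t\ \text{ for }t>j,\qquad\|w\|_j\le r,\qquad|w_j|\le r^2 .
\end{equation}
To get $\cP_{2n}$, we sort the words according to the set that contains $u_{2n}$. To
pass from $\cP_j$ to $\cP_{j-1}$, we split each element three times.
\begin{enumerate}
\item We split according to the set that contains $(u_{j-1},\eta_j)$, and according
to whether $j$ is good. This gives at most $2K_3$ parts.
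\item We split according to the digit $a_j$. If $j>n$, there is one part. If
$j\le n$, there are at most $N^m$ parts, and by Step~2 at most $(N-1)^m$ parts when
$j$ is good.
\item We split as in Lemma~\ref{l_ref}. The number of parts is at most
$(1+16B)^{d_j(a)}$ for every word $a$ of the set being split.
\end{enumerate}
After that, $|w_{j-1}|\le r^2$ and
$\|w\|_{j-1}^2=|w_{j-1}|^2+B^2\|w\|_j^2\le r^4+r^2/4\le r^2$. So \eqref{cell} holds
with $j-1$ in place of $j$.

These splittings form a rooted tree whose terminal vertices are the elements of
$\cP_0$, that is, single words. A random descent from the root, with a uniform choice
at each vertex, reaches a terminal vertex with probability equal to the reciprocal of
the product of the branching numbers along its path. Hence $|\cB|$ does not exceed the
largest of these products. By Step~1,
\[
|\cB|\le(2K_3)^{2n+1}\,N^{mn}(1-1/N)^{mn/2}\,\max_{a\in\cB}(1+16B)^{\sum_jd_j(a)} .
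\]
By Lemma~\ref{l_det}, the last factor is at most $K^n$. None of the numbers $r$,
$K_3$, $B$, $d$ depends on $m$ or on the weights. This proves
Proposition~\ref{p_count}, and completes the proof of Theorem~\ref{t_sq}.\qed

\section{Applications}\label{s5}

\subsection{Finite-dimensional systems}

Let $H=E=\R^d$ and $S(u,\eta)=F(u)+\eta$, where $F$ is any smooth map such that
$|F(u)|\le q|u|+C$ with $q<1$. Take $\phi(x)=(\sin2\pi x,\dots,\sin2\pi dx)$. Then
(AC) holds with a large ball $X$, and (ALC) holds since the vectors $\phi'(x)$ span
$\R^d$. So for suitable $N$, $m$ and for {\it every\/} $\varepsilon\in(0,1]$, the map
\[
(\om,u)\mapsto\Bigl(N\om,\ F(u)+\frac\varepsilon m\sum_{i=1}^m\phi(\om^i)\Bigr)
\]
has finitely many physical measures. By Fubini's theorem their basins cover almost
all of $\T^m\times\R^d$. The map $F$ itself may have infinitely many sinks, or no
physical measure at all.

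\subsection{The Navier--Stokes system}

Let $\Omega\subset\R^2$ be a bounded domain with smooth boundary, and let $\nu>0$.
Denote by $H$ and $V$ the closures, in $L^2$ and in $H^1$, of the smooth compactly
supported divergence-free vector fields, and put $E=L^2(0,1;H)$. We consider the
problem
\begin{equation}\label{NS}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f(t)+\eta(t),\qquad
\operatorname{div}u=0,\qquad u|_{\partial\Omega}=0 .
\end{equation}
Here $f\in L^2_{\rm loc}(\R;H)$ is $1$-periodic, and $\eta(k-1+t)=\eta_k(t)$ for
$0\le t<1$, where $\eta_k\in E$ is given by \eqref{force}. We assume that
\begin{equation}\label{span}
\text{the span of }\{\phi'(x),\ x\in\T\}\text{ is dense in }E .
\end{equation}
For example, let $h_0\in E$ be arbitrary, let $h_1,h_2,\dots$ be smooth
divergence-free fields with compact support in $(0,1)\times\Omega$ and with dense span
in $E$, and let
\begin{equation}\label{ex}
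\phi(x)=(1-\cos2\pi x)\,h_0+\sum_{j\ge1}\varepsilon_j\sin(2\pi jx)\,h_j,
\end{equation}
where the numbers $\varepsilon_j>0$ decay sufficiently fast. This curve satisfies
\eqref{span} and $\phi(0)=0$, and it does not depend on $\nu$.

\begin{theorem}\label{t_NS}
Let \eqref{span} hold, and let $\nu>0$ and $f$ be arbitrary. For all sufficiently
large $N$, all $m\ge m_0(N)$ and any weights, the sequence $u_k=u(k)$ satisfies the
conclusion of Theorem~\ref{t_fin}. If $f=0$ and $\phi(0)=0$, then it also satisfies
the conclusion of Theorem~\ref{t_mix}.
\end{theorem}

\begin{proof}
Let $S(u_0,\eta)=u(1)$. We use the following classical facts (see
\cite{Tem79,KS12}). For $(u_0,\eta)\in H\times E$ there is a unique solution in the
space $\mathcal X=L^2(0,1;V)\cap H^1(0,1;V^*)$. On bounded sets of data, its norm in
$\mathcal X$ and the norm of $u(1)$ in $V$ are bounded. If $\alpha_1>0$ is the first
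eigenvalue of the Stokes operator, then
\begin{equation}\label{en}
|u(1)|\le e^{-\nu\alpha_1}|u_0|+\|f+\eta\|_{L^1(0,1;H)} .
\end{equation}
The nonlinear term is a bounded bilinear map from $\mathcal X\times\mathcal X$ to
$L^2(0,1;V^*)$. The linearised problem is uniquely solvable in $\mathcal X$, with a
bound depending only on $\|u\|_{\mathcal X}$. By the implicit function theorem, $S$ is
therefore $C^\infty$, and its derivatives are bounded on bounded sets.

Let $\cK$ be the closed convex hull of $\phi(\T)\cup\{0\}$. By \eqref{en}, a large
closed ball $B_0\subset H$ is invariant and absorbs bounded sets. The closure $X$ of
$S(B_0\times\cK)$ has the same two properties, and it is compact because $V$ is
compactly embedded in $H$. A smooth map that sends bounded sets to relatively compact
sets has compact derivatives. So (AC) holds.

Let $U(t)$ be the resolving operator of the linearised equation from time $t$ to time
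$1$. Then $D_\eta S\,h=\int_0^1U(t)h(t)\,dt$. If $\xi$ is orthogonal to all
$D_\eta S\,\phi'(x)$, then $U(t)^*\xi=0$ for almost all $t$, by \eqref{span}. Since
$U(t)\to I$ weakly as $t\to1$, it follows that $\xi=0$. So (ALC) holds. Finally, if
$f=0$ and $\phi(0)=0$, then (GD) follows from \eqref{en}.
\end{proof}

\begin{remark}
For the curve \eqref{ex} and the weights $\lambda_i=1/m$, the mean of $\eta_k$ is
$h_0$, and its fluctuations are of order $m^{-1/2}$ in mean square. So the exponential
mixing in Theorem~\ref{t_NS} holds for deterministic forces which, with probability
close to one at each step, are arbitrarily close to a given periodic force of any
size. With the weights $\lambda_i=\varepsilon/m$, the first assertion of the theorem
applies to perturbations of $f$ that are uniformly small.
\end{remark}

\begin{thebibliography}{KNS20}
\small

\bibitem[ABV00]{ABV00} J.~F. Alves, C.~Bonatti, and M.~Viana, \emph{SRB measures for
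partially hyperbolic systems whose central direction is mostly expanding}, Invent.
Math. \textbf{140} (2000), 351--398.

\bibitem[Ara00]{Ara00} V.~Ara\'ujo, \emph{Attractors and time averages for random
maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{17} (2000), 307--369.

\bibitem[AGT06]{AGT06} A.~Avila, S.~Gou\"ezel, and M.~Tsujii, \emph{Smoothness of
solenoidal attractors}, Discrete Contin. Dyn. Syst. \textbf{15} (2006), 21--35.

\bibitem[BV00]{BV00} C.~Bonatti and M.~Viana, \emph{SRB measures for partially
hyperbolic systems whose central direction is mostly contracting}, Israel J. Math.
\textbf{115} (2000), 157--193.

\bibitem[Bre60]{Bre60} L.~Breiman, \emph{The strong law of large numbers for a class
of Markov chains}, Ann. Math. Statist. \textbf{31} (1960), 801--803.

\bibitem[CL22]{CL22} R.~Castorrini and C.~Liverani, \emph{Quantitative statistical
properties of two-dimensional partially hyperbolic systems}, Adv. Math. \textbf{409}
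(2022).

\bibitem[CS83]{CS83} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the
integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys.
\textbf{90} (1983), 207--218.

\bibitem[DL16]{DL16} J.~De Simoi and C.~Liverani, \emph{Statistical properties of
mostly contracting fast-slow partially hyperbolic systems}, Invent. Math.
\textbf{206} (2016), 147--227.

\bibitem[Dol00]{Dol00} D.~Dolgopyat, \emph{On dynamics of mostly contracting
diffeomorphisms}, Comm. Math. Phys. \textbf{213} (2000), 181--201.

\bibitem[Dol02]{Dol02} D.~Dolgopyat, \emph{On mixing properties of compact group
extensions of hyperbolic systems}, Israel J. Math. \textbf{130} (2002), 157--205.

\bibitem[Dol04]{Dol04} D.~Dolgopyat, \emph{Limit theorems for partially hyperbolic
systems}, Trans. Amer. Math. Soc. \textbf{356} (2004), 1637--1689.

\bibitem[FP67]{FP67} C.~Foia\c s and G.~Prodi, \emph{Sur le comportement global des
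solutions non-stationnaires des \'equations de Navier--Stokes en dimension 2}, Rend.
Sem. Mat. Univ. Padova \textbf{39} (1967), 1--34.

\bibitem[GK26]{GK26} P.~Gao and S.~Kuksin, \emph{Long-time behaviour of dynamical
systems driven by bounded mixing noises}, arXiv:2607.05981.

\bibitem[GMT22]{GMT22} P.~Giulietti, S.~Marmi, and M.~Tanzi, \emph{Random-like
properties of chaotic forcing}, J. London Math. Soc. \textbf{106} (2022).

\bibitem[HM06]{HM06} M.~Hairer and J.~C. Mattingly, \emph{Ergodicity of the 2D
Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math.
\textbf{164} (2006), 993--1032.

\bibitem[Jam64]{Jam64} B.~Jamison, \emph{Asymptotic behavior of successive iterates
of continuous functions under a Markov operator}, J. Math. Anal. Appl. \textbf{9}
(1964), 203--214.

\bibitem[Kuk26]{Kuk26} S.~Kuksin, \emph{Long-time behaviour of solutions for
equations with randomness}, arXiv:2611.14396.

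\bibitem[KNS20]{KNS20} S.~Kuksin, V.~Nersesyan, and A.~Shirikyan, \emph{Exponential
mixing for a class of dissipative PDEs with bounded degenerate noise}, Geom. Funct.
Anal. \textbf{30} (2020), 126--187.

\bibitem[KS12]{KS12} S.~Kuksin and A.~Shirikyan, \emph{Mathematics of Two-Dimensional
Turbulence}, Cambridge University Press, Cambridge, 2012.

\bibitem[KS25]{KS25} S.~Kuksin and A.~Shirikyan, \emph{Mixing for dynamical systems
driven by stationary noises}, Geom. Funct. Anal. \textbf{35} (2025), 1346--1399.

\bibitem[KS26]{KS26} S.~Kuksin and A.~Shirikyan, \emph{Markovian reduction and
exponential mixing in total variation for random dynamical systems}, J. Dynam.
Differential Equations \textbf{38} (2026), 437--454.

\bibitem[LLL26]{LLL26} Q.~Lin, R.~Liu, and K.~Lu, \emph{Spectral gap for the
stochastic primitive equations under degenerate Brownian forcing}, arXiv:2610.05814.

\bibitem[LLS26]{LLS26} R.~Liu, K.~Lu, and L.~Shi, \emph{Polynomial mixing for the 3D
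damped cubic nonlinear Schr\"odinger equation with degenerate noise},
arXiv:2609.08645.

\bibitem[LWY13]{LWY13} K.~Lu, Q.~Wang, and L.-S. Young, \emph{Strange attractors for
periodically forced parabolic equations}, Mem. Amer. Math. Soc. \textbf{224} (2013).

\bibitem[Pal00]{Pal00} J.~Palis, \emph{A global view of dynamics and a conjecture on
the denseness of finitude of attractors}, Ast\'erisque \textbf{261} (2000), 335--347.

\bibitem[Pli72]{Pli72} V.~A. Pliss, \emph{On a conjecture of Smale}, Differ. Uravn.
\textbf{8} (1972), 268--282.

\bibitem[Tem79]{Tem79} R.~Temam, \emph{Navier--Stokes Equations}, North-Holland,
Amsterdam, 1979.

\bibitem[Tsu01]{Tsu01} M.~Tsujii, \emph{Fat solenoidal attractors}, Nonlinearity
\textbf{14} (2001), 1011--1027.

\bibitem[Tsu05]{Tsu05} M.~Tsujii, \emph{Physical measures for partially hyperbolic
surface endomorphisms}, Acta Math. \textbf{194} (2005), 37--132.

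\end{thebibliography}
\end{document}
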